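\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\def\RR{{\mathbf R}}
\def\CC{{\mathbf C}}
\def\NN{{\mathcal N}}
\def\TT{{\mathcal T}}
\def\EE{{\mathcal E}}
\def\eps{\varepsilon}
\DeclareMathOperator{\sech}{sech}

\title[Nagumo norms and solitary water waves]{Exponential type Nagumo norms and non-existence of solitary water waves with weak surface tension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the two-dimensional gravity-capillary water wave problem has no small solitary wave of Korteweg--de Vries type, for every Bond number strictly between $0$ and $1/3$. No symmetry, decay rate or number of crests is assumed. We also obtain an asymptotic formula, and a lower bound, for the exponentially small ripples of generalized solitary waves. Exponential type Nagumo norms control the Fourier transform of the wave up to the resonant wave number. The constant in the formula is the residue of a Borel transform, and a change of unknown shows that it never vanishes.
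\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The equation that Korteweg and de Vries \cite{KdV} derived in 1895 includes surface tension. It predicts a solitary wave of elevation whenever the Bond number is less than $1/3$. We study whether the exact equations have such a wave.

Consider a steady irrotational plane flow over a flat bed, with undisturbed depth $h_0$ and speed $c_0$. Put $\alpha=gh_0/c_0^2$ and $\beta=T/(h_0c_0^2)$, where $T$ is the surface tension divided by the density. The Froude number is $\alpha^{-1/2}$ and the Bond number is $\beta/\alpha$. In the units $h_0,c_0$, the inverse $z$ of the complex potential maps the strip $\{x+i\nu:-1<\nu<0\}$ onto the fluid, and the line $\nu=-1$ onto the bed $\Im z=-1$. Let $\eta(x)=\Im z(x)$ be the elevation of the surface, and let $D=-i\partial_x$. Then
\begin{equation}\label{zeta}
z'(x+i\nu)=1+\zeta,\qquad \zeta=\frac{De^{-(1+\nu)D}}{\sinh D}\,\eta .
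\end{equation}
On the surface $\zeta=u+iv$, with $u=(D\coth D)\eta$ and $v=\eta'$. Bernoulli's condition reads
\begin{equation}\label{bern}
\frac1{2|z'|^2}-\frac12+\alpha\eta-\beta\,\frac{(1+u)v'-vu'}{|z'|^3}=0,\qquad |z'|^2=(1+u)^2+v^2 .
\end{equation}
A \emph{wave} is a real solution $\eta$ with three bounded continuous derivatives. It is \emph{solitary} if $\eta\not\equiv0$ and $\eta(x)\to0$ as $x\to\pm\infty$.

Separating the linear terms, we write \eqref{bern} as
\begin{equation}\label{eq}
P(D)\eta=N(u,v,u',v'),\qquad P(\xi)=\xi\coth\xi-\alpha-\beta\xi^2 .
\end{equation}
The function $N$ is holomorphic at $0\in\CC^4$, is independent of $\alpha$, is even in the pair $(v,u')$, and satisfies
\begin{equation}\label{N}
N=\tfrac32u^2-\tfrac12v^2+\beta(2uv'+vu')+(\text{terms of degree}\ge3).
\end{equation}

Let $0<\beta<1/3$, $\sigma=1/3-\beta$ and $\alpha\le1$. The expansion
$$\frac{P(\xi)}{\xi^2}=\frac{1-\alpha}{\xi^2}+\sum_{j\ge1}\frac2{\xi^2+\pi^2j^2}-\beta$$
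shows that $P$ has exactly one positive zero $k$, that $P'(k)<0$, and that $P>0$ on $(0,k)$. For $\alpha=1$ we write $m$ and $k_0$ in place of $P$ and $k$. For $\alpha$ slightly less than $1$, there are also two zeros $\pm i\eps$, with $1-\alpha\sim\sigma\eps^2$, and $k=k_0+O(\eps^2)$. The Korteweg--de Vries wave is
$$\eta_0(x)=\sigma\eps^2\sech^2(\eps x/2).$$

Exact solitary waves close to $\eta_0$ exist for $\beta=0$ \cite{FH}, and the corresponding waves of depression exist for $\beta>1/3$ \cite{AK}. For $0<\beta<1/3$, the long wave is in resonance with ripples of wave number $k$. Beale \cite{Be}, Sun \cite{Su1}, and Iooss and Kirchg\"assner \cite{IK2} constructed \emph{generalized} solitary waves, which carry such ripples at infinity. Sun and Shen \cite{SS} and Lombardi \cite{Lo1,Lo2} showed that the ripples can be exponentially small. These upper bounds leave open whether the ripples can vanish.

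The expected answer is no. It is known for a model equation \cite{AM} and for generic reversible systems \cite{Lo2}. For water waves, Sun \cite{Su2} proved it when the Bond number is sufficiently close to $1/3$. For other Bond numbers, the evidence known to us consists of the formal asymptotics of Yang and Akylas \cite{YA} and the computations of Champneys, Vanden-Broeck and Lord \cite{CVL}.

\subsection{Main results}

The first theorem settles the question on the whole interval.

\begin{theorem}\label{T1}
For every compact set $\mathcal B\subset(0,1/3)$ there is $\rho>0$ such that, for $\beta\in\mathcal B$ and $0\le\alpha\le1$, equation \eqref{bern} has no solitary wave with $\|\eta\|_{C^3}\le\rho$.
\end{theorem}

The essential case is $\alpha\to1^-$. Since the statement is locally uniform in $\beta$, one may equally well fix the Bond number. Some restriction on $\alpha$ is necessary, because small solitary wave packets exist for certain $\alpha>1$ \cite{IK1}.

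The obstruction is found in the Borel plane. The symbols that produce $u,v,u',v'$ from $\eta$ are
$$M_1=\xi\coth\xi,\qquad M_2=i\xi,\qquad M_3=i\xi^2\coth\xi,\qquad M_4=-\xi^2 .$$
Let $\NN(w)$ be the Taylor series of $N$ evaluated at $(M_1w,\dots,M_4w)$, with products replaced by convolutions. For functions supported in $\xi\ge0$ the convolution is $\int_0^\xi f(s)g(\xi-s)\,ds$, and the series converges on every interval $[0,\xi]$ on which $w$ is bounded. The Borel transform of \eqref{eq} at $\alpha=1$, for a formal solution $-4\sigma x^{-2}+\cdots$, is
\begin{equation}\label{borel}
m(\xi)w(\xi)=\NN(w)(\xi),\qquad w(\xi)=4\sigma\xi+O(\xi^{5/2})\quad(\xi\to0^+).
\end{equation}

\begin{theorem}\label{T2}
For every $\beta\in(0,1/3)$, problem \eqref{borel} has a unique continuous solution on $[0,k_0)$. The limit
$$\Theta(\beta)=2\pi\lim_{\xi\to k_0^-}(k_0-\xi)\,w(\xi)$$
exists, and $0<\Theta(\beta)<\infty$.
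\end{theorem}

This constant determines the size of the ripples.

\begin{theorem}\label{T3}
Consider a sequence of waves with $\beta\to\beta_0\in(0,1/3)$, $\alpha\to1^-$ and $\|\eta\|_{C^3}\to0$. Suppose that, for a fixed $\theta>0$ and a sequence of numbers $a\ge0$,
\begin{equation}\label{H}
|\eta(x)-\eta_0(x)|\le o(\eps^2)\,e^{-\theta\eps|x|}+a\qquad\text{uniformly in }x\in\RR .
\end{equation}
Then
\begin{equation}\label{lower}
\liminf\ a\,e^{\pi k/\eps}\ge\Theta(\beta_0).
\end{equation}
More precisely, suppose that $a\le\eps^5$, and put $a_*=a+e^{-\pi k/\eps}$. There are $c_\pm\in\CC$ such that $\eta(x)=\Re(c_\pm e^{ikx})+o(a_*)$ for $\eps^{-3}\le\pm x\le2\eps^{-3}$, and
\begin{equation}\label{jump}
|c_+-c_-|=2\,\Theta(\beta_0)\,e^{-\pi k/\eps}+o(a_*).
\end{equation}
\end{theorem}

For even waves with ripples $a\cos(k|x|+\omega)$, and $\sin\omega$ bounded away from zero, this gives $a\sim\Theta(\beta_0)e^{-\pi k/\eps}/|\sin\omega|$.

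Our norms resemble those of Luo, Chen and Zhang \cite{LCZ}, from whom we take the factor $1+\xi^2$ and the large parameter in the exponent. They solve convolution equations in the Borel plane with norms that combine the exponential weights of Costin and Tanveer \cite{CT} with a Nagumo weight, that is, a power of the distance to the edge of the domain. In \cite{LCZ}, one such power compensates for a derivative. Here it compensates for the division by $P$, and the next convolution restores it. This allows us to follow the solution up to the singular point $\xi=k$, uniformly in $\eps$.

Two other ideas are borrowed. The passage from the Fourier transform of a long wave to a Volterra equation is a formal method of Akylas and Yang \cite{AY,YA}, related to the Borel summation in \cite{PRG}. The use of signs to show that a Stokes constant is not zero is familiar for model problems \cite{GJ,GS}; see \cite{BGLP} for recent work on the fifth order KdV equation. The nonlinearity \eqref{N} has terms of both signs. What makes a sign argument possible for water waves is the identity \eqref{positive}.

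\subsection{Plan of the paper}
Part 1 concerns convolution equations. Section \ref{S2} introduces the norms, and Section \ref{S3} contains the key lemma, which inverts the linearized operator. In Section \ref{S4} we solve the equation truncated just below $k$ and let $\eps\to0$. Theorem \ref{T2} is proved in Section \ref{S5}.

Part 2 returns to waves. After the local estimates of Section \ref{S6}, we prove Theorem \ref{T3} in Section \ref{S7} and deduce Theorem \ref{T1} in Section \ref{S8}.

\subsection{Notations and related problems}
\begin{itemize}
\item The parameter $\beta$ stays in a compact subset of $(0,1/3)$. Constants $C$, and those implied by $O(\cdot)$, are independent of $\beta$ and of the small number $\eps$.
\item We put $L=\pi/\eps$, $\langle\xi\rangle^2=1+\xi^2$ and $P_0(\xi)=\sigma(\xi^2+\eps^2)$.
\item The Fourier transform is $\hat f(\xi)=\frac1{2\pi}\int f(x)e^{-ix\xi}dx$, so that $\widehat{fg}=\hat f*\hat g$.
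\item The transform of $\eta_0$ is $\phi_0=2\sigma\xi/\sinh L\xi$. It satisfies
\begin{equation}\label{phi0}
P_0\phi_0=\tfrac32\phi_0*\phi_0,\qquad 4\sigma|\xi|\le e^{L|\xi|}\phi_0(\xi)\le4\sigma(|\xi|+\eps).
\end{equation}
In particular $\|\phi_0\|_{L^1}\le C\eps^2$ and $\|\phi_0\|_{L^\infty}\le C\eps$.
\end{itemize}

We do not treat waves of large amplitude, and we do not claim that $\rho$ stays bounded below as $\beta$ tends to $0$ or to $1/3$.

\part{Nagumo norms and convolution equations}

Multiplying a Fourier transform by $e^{L\xi}$ commutes with convolutions and with symbols. Hence, as $\eps\to0$, the positive frequency axis turns into a ray of the Borel plane. The norms of this part are chosen to survive that limit.

\section{Nagumo norms and convolution}\label{S2}

Let $R\ge1$ and $0<\eps\le1/R$, and put $\lambda=L-R$, so that $\lambda\ge2/\eps$. For real $\xi$, set
$$t(\xi)=\min(1,|\xi|+\eps),\quad \delta(\xi)=\min\bigl(1,\bigl||\xi|-k\bigr|+\eps\bigr),\quad E(\xi)=\frac{e^{-\lambda\min(|\xi|,k)}}{1+\xi^2}.$$
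Until $R$ is fixed in Section \ref{S4}, constants are also independent of $R$.

\begin{definition}
For $j\ge0$ and $n\in\{0,1\}$, let $\EE_{j,n}$ be the Banach space of measurable functions on $\RR$ such that
$$\|f\|_{j,n}=\sup_{\xi\in\RR}\frac{|f(\xi)|\,\delta(\xi)^n}{t(\xi)^jE(\xi)}<\infty .$$
\end{definition}

The norm increases with $j$ and decreases with $n$. By \eqref{phi0} and the inequality $t^{1/6}e^{-R|\xi|}\le CR^{-1/6}$,
\begin{equation}\label{small}
\|\phi_0\|_{1,0}\le C,\qquad \|\phi_0\|_{5/6,0}\le CR^{-1/6}.
\end{equation}
The quotient $P/P_0$ is analytic and even in both $\xi$ and $\eps$, and equals $1$ at the origin. Together with the simplicity of the zeros $\pm k$, this gives
\begin{equation}\label{P}
\begin{gathered}
P=P_0\,(1+O(t^2))\quad\text{for }|\xi|\le k,\\
|P|\ge C^{-1}t^2\langle\xi\rangle^2\min\bigl(1,\bigl||\xi|-k\bigr|\bigr)\quad\text{on }\RR .
\end{gathered}
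\end{equation}
Let $J=[-k+\eps,k-\eps]$. Division by $P$ on $J$ raises the Nagumo index $n$ by one:
\begin{equation}\label{div}
\|1_Jf/P\|_{j,1}\le C\|f\|_{j+2,0}.
\end{equation}
Convolution lowers it again.

\begin{proposition}\label{conv}
Let $1/2\le i,j\le5$. Then
$$\|f*g\|_{i+j+1,0}\le C\|f\|_{i,1}\|g\|_{j,1}.$$
Moreover, for $0\le\xi\le k/2$,
\begin{equation}\label{outside}
\int_{\RR\setminus[0,\xi]}|f(s)g(\xi-s)|\,ds\le C\eps\,t(\xi)^{i+j}E(\xi)\,\|f\|_{i,1}\|g\|_{j,1}.
\end{equation}
\end{proposition}

\begin{proof}
Take both norms equal to $1$, and write $s'=\xi-s$. By symmetry it suffices to take $\xi\ge0$ and to integrate over $s\le s'$. Then $s'\ge\xi/2$, so
$$E(s)E(s')\le\frac{4e^{-\lambda y}}{1+s^2}E(\xi),\qquad y=\min(|s|,k)+\min(s',k)-\min(\xi,k).$$
The functions $t$ and $\delta$ are $1$-Lipschitz and at least $\eps$. Moving their argument by a distance $d$ therefore changes them by a factor at most $1+d/\eps$.

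Suppose first that $s\le0$ or $s'\ge k$. Then $y\ge\min(|s|,k)$. The range $|s|\ge k$ contributes at most $C\eps^{-2}e^{-2k/\eps}E(\xi)$. In the range $|s|\le k$ we compare $s$ with $0$ and $s'$ with $\xi$. This bounds its contribution by
$$CE(\xi)\frac{\eps^it(\xi)^j}{\delta(\xi)}\int_\RR\Bigl(1+\frac{|s|}\eps\Bigr)^{12}e^{-2|s|/\eps}ds .$$
Both quantities are at most $C\eps\,t^{i+j}E/\delta$, evaluated at $\xi$. Since $\eps\le Ct\delta$, this is of the required size. It also proves \eqref{outside}, because $\delta\ge1/C$ on $[0,k/2]$.

Suppose now that $0<s\le s'<k$, so that $y=\max(\xi-k,0)$. If $\xi\le k/2$, the integrand is at most $Ct(\xi)^{i+j}E(\xi)$, and the interval has length at most $Ct(\xi)$. If $\xi>k/2$, then $t(\xi)\ge1/C$. We have $0\le s-y\le\min(k-s',k/2)$, and hence
$$\delta(s')\ge t(s-y)\ge\frac{t(s)}{1+y/\eps},\qquad \delta(s)\ge\frac1{C(1+y/\eps)}.$$
The contribution is then at most
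$$CE(\xi)(1+y/\eps)^2e^{-2y/\eps}\int_0^kt(s)^{i-1}ds\le CE(\xi).\qedhere$$
\end{proof}

\section{The key lemma}\label{S3}

The linearization at $\phi_0$ leads to the operators
$$\TT\varphi=\frac{3\cdot1_J}{P}\,(\phi_0*\varphi),\qquad \TT_0\varphi=\frac3{P_0}\,(\phi_0*\varphi).$$

\begin{lemma}[Key Lemma]\label{key}
If $R$ is large enough and $\eps\le1/R$, then $I-\TT$ is invertible on the even functions of $\EE_{5/2,1}$. The norm of its inverse is bounded independently of $R$ and $\eps$.
\end{lemma}

We first prove the corresponding statement without weights.

\subsection{The operator on $L^1$}

\begin{proposition}\label{L1}
If $\varphi\in L^1$ and $\int\xi\phi_0\varphi\,d\xi=0$, then
$$\|\varphi\|_{L^1}\le C\|(I-\TT_0)\varphi\|_{L^1}.$$
For small $\eps$, the operator $I-\TT$ has a uniformly bounded inverse on the even functions of $L^1$.
\end{proposition}

\begin{proof}
After the dilation $\xi=\eps s$, the operator $\TT_0$ is convolution with $6s/\sinh\pi s$ followed by division by $1+s^2$. It is thus a fixed compact operator on $L^1$. An element of the kernel of $I-\TT_0$ is the transform of a solution of $\sigma(\eps^2y-y'')=3\eta_0y$ that vanishes at infinity. Such a solution is a multiple of $\eta_0'$, so the kernel is spanned by the odd function $\xi\phi_0$. The Fredholm alternative gives the inequality, and the invertibility of $I-\TT_0$ on even functions.

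By \eqref{P}, $|1_J/P-1/P_0|\le C/\eps$. Hence $\TT-\TT_0$ has norm $O(\eps)$ on $L^1$.
\end{proof}

\subsection{Proof of Lemma \ref{key}}

\begin{proof}
Write $\|\cdot\|$ for $\|\cdot\|_{5/2,1}$, and $\varrho=t^{5/2}E/\delta$ for its weight. Let $f\in\EE_{5/2,1}$ be even. Then $\|f\|_{L^1}\le C\eps^{7/2}\|f\|$. By Proposition \ref{L1}, the equation $\varphi=f+\TT\varphi$ has a unique even solution in $L^1$, and $\|\varphi\|_{L^1}\le C\eps^{7/2}\|f\|$. Since $\TT\varphi$ is bounded and supported in $J$, the norm $\|\varphi\|$ is finite. We estimate $\TT\varphi$ for $\xi\ge0$ in three regions, defined by a small $\xi_1$ and a large $\Lambda$.

Let $\Lambda\eps\le\xi\le\xi_1$. By \eqref{phi0}, the interval $[0,\xi]$ contributes to $|\phi_0*\varphi|(\xi)$ at most
$$4\sigma(1+\xi_1^2)\,\|\varphi\|\,\frac{E(\xi)}{\delta(\xi)}\int_0^\xi(s+\eps)(\xi-s+\eps)^{5/2}ds .$$
The last integral is at most $\frac4{63}(\xi+2\eps)^{9/2}$. The rest of the convolution is bounded by \eqref{outside}, with $i=1$ and $j=5/2$. Since $P(\xi)\ge\sigma\xi^2(1-C\xi_1^2)$, we obtain
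$$|\TT\varphi(\xi)|\le\Bigl(\frac{16}{21}+C\xi_1^2+\frac C\Lambda\Bigr)\|\varphi\|\,\varrho(\xi).$$
Fix $\xi_1$ and $\Lambda$ so that the bracket is at most $9/10$.

Let $\xi\ge\xi_1$. Here $t$ is bounded below, so Proposition \ref{conv}, \eqref{small} and \eqref{div} give $|\TT\varphi|\le CR^{-1/6}\|\varphi\|\varrho$. For large $R$, this factor is also at most $9/10$.

Let $\xi\le\Lambda\eps$. Then
$$|\TT\varphi|\le C\eps^{-2}\|\phi_0\|_{L^\infty}\|\varphi\|_{L^1}\le C\eps^{5/2}\|f\|\le C\|f\|\varrho .$$
Altogether, $\|\varphi\|\le C\|f\|+\frac9{10}\|\varphi\|$.
\end{proof}

\section{The truncated equation and its limit}\label{S4}

\subsection{A contraction mapping}

\begin{proposition}\label{trunc}
For small $\eps$ there is an even function $\Phi$, supported in $J$, such that $P\Phi=\NN(\Phi)$ on $J$ and
\begin{equation}\label{Phi}
|\Phi-\phi_0|\le C\,\frac{t^{5/2}e^{-L|\xi|}}{\delta}\ \text{ on }J,\qquad
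|\NN(\Phi)|\le C\,\frac{e^{-L\min(|\xi|,k)}}{1+\xi^2}\ \text{ on }\RR .
\end{equation}
\end{proposition}

\begin{proof}
Write $\NN(\phi)=\frac32\phi*\phi+\NN_1(\phi)$, for $\phi$ supported in $J$. On $J$, the symbols $M_2,M_3$ are $O(t)$, while $M_1-1$ and $M_4$ are $O(t^2)$. By \eqref{N}, each quadratic term of $\NN_1$ therefore carries two additional powers of $t$. By Proposition \ref{conv}, it maps $\EE_{5/6,1}$ into $\EE_{14/3,0}\subset\EE_{9/2,0}$. For $n\ge3$, the same proposition gives
$$\|f_1*\dots*f_n\|_{9/2,0}\le C^n\|f_1\|_{5/6,1}\cdots\|f_n\|_{5/6,1}.$$
The series $\NN_1$ thus has a convergent majorant independent of $R$ and $\eps$. For $\phi,\tilde\phi$ supported in $J$ and lying in a fixed small ball of $\EE_{5/6,1}$, we get
\begin{equation}\label{lip}
\|\NN_1(\phi)-\NN_1(\tilde\phi)\|_{9/2,0}\le C\bigl(\|\phi\|_{5/6,1}+\|\tilde\phi\|_{5/6,1}\bigr)\|\phi-\tilde\phi\|_{5/6,1}.
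\end{equation}

Put $\Phi=\phi_0+\varphi$. By \eqref{phi0}, the equation and the support condition together say that
$$(I-\TT)\varphi=(1_J-1)\phi_0+\frac{1_J}P\Bigl[(P_0-P)\phi_0+\tfrac32\varphi*\varphi+\NN_1\bigl(1_J(\phi_0+\varphi)\bigr)\Bigr].$$
The right side is even when $\varphi$ is. Consider it on the ball of radius $R^{-1/7}$ in $\EE_{5/2,1}$. By \eqref{small}--\eqref{div}, Proposition \ref{conv} and \eqref{lip}, its norm is at most $CR^{-1/6}$ and its Lipschitz constant is at most $CR^{-1/7}$. For $R$ large, Lemma \ref{key} and the contraction principle give a solution in this ball.

We fix such an $R$ from now on. Then $e^{R\min(|\xi|,k)}\le C$, and \eqref{Phi} follows.
\end{proof}

\subsection{Passage to the Borel plane}

We shall often use the formula
\begin{equation}\label{diff}
\NN(\phi)-\NN(\tilde\phi)=\sum_{j=1}^4b_j*\bigl(M_j(\phi-\tilde\phi)\bigr).
\end{equation}
Here $b_j$ is the convolution series of the $j$-th partial derivative of $N$, averaged over the segment from $\tilde\phi$ to $\phi$.

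\begin{lemma}\label{stab}
Fix $\beta$. Let $W_n$ be measurable functions on $[0,k_0)$, uniformly bounded on each compact subset. Assume that $mW_n-\NN(W_n)\to0$ locally uniformly in $(0,k_0)$, and that $\limsup_n|W_n(\xi)-4\sigma\xi|\le C\xi^{5/2}$ for small $\xi>0$. Then $W_n$ converges locally uniformly in $(0,k_0)$ to a continuous solution of \eqref{borel}.
\end{lemma}

\begin{proof}
Let $d(\xi)=\limsup_{n,n'\to\infty}|W_n(\xi)-W_{n'}(\xi)|$, so that $d=O(\xi^{5/2})$. Apply \eqref{diff} to $W_n$ and $W_{n'}$. The $b_j$ are uniformly bounded on compact sets. By \eqref{N}, for small $s$ we have $\limsup|b_1(s)|\le12\sigma s+Cs^2$, and $\limsup|b_j(s)|\le Cs$ for $j\ge2$. Fatou's lemma gives, for small $\xi$,
$$d(\xi)\le\frac{12+C\xi}{\xi^2}\int_0^\xi(\xi-s)\,d(s)\,ds .$$
Since $12\cdot\frac4{63}<1$, the supremum of $d(\xi)/\xi^{5/2}$ on a small interval $(0,\xi_1]$ is zero. On compact subsets of $[\xi_1,k_0)$ we have $d(\xi)\le C\int_0^\xi d$, so $d=0$ by Gronwall's lemma.

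Thus $W_n$ converges pointwise, and hence in $L^1$ on compact sets, to some $w$. It follows that $\NN(W_n)$ converges locally uniformly to the continuous function $\NN(w)$. Division by $m$ completes the proof.
\end{proof}

\begin{proposition}\label{limit}
Problem \eqref{borel} has a unique continuous solution on $[0,k_0)$, and the limit $\Theta$ exists and is finite. As $\eps\to0$ and $\beta\to\beta_0$,
\begin{equation}\label{Nk}
\frac{2\pi}{|P'(k)|}\,e^{Lk}\,\NN(\Phi)(k)\longrightarrow\Theta(\beta_0).
\end{equation}
\end{proposition}

\begin{proof}
Uniqueness follows from Lemma \ref{stab}, applied to a sequence that alternates between two solutions.

Let $\Phi^\pm=1_{\{\pm\xi>0\}}\Phi$ and $W=e^{L\xi}\Phi^+$. Apply \eqref{diff} to $\Phi$ and $\Phi^+$. Proposition \ref{conv} gives $\|b_j\|_{5/6,1}\le C$. Hence $|b_j(\xi-s)|\le C\eps^{-1}e^{-L\xi}$ for $s<0\le\xi\le k$. Since $\|\Phi^-\|_{L^1}\le C\eps^2$, we obtain
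\begin{equation}\label{onesided}
e^{L\xi}\NN(\Phi)=\NN(W)+O(\eps)\qquad\text{on }[0,k].
\end{equation}
In particular $PW=\NN(W)+O(\eps)$ on $(0,k-\eps]$. By \eqref{phi0} and \eqref{Phi}, Lemma \ref{stab} applies, with the parameter $\beta_0$, along any sequence $\eps\to0$, $\beta\to\beta_0$. So the solution $w$ exists, and $W\to w$ locally uniformly in $(0,k_0)$.

It remains to reach the end point. We have $|W|\le Ct/\delta$. A term of degree $n\ge2$ in $\NN(W)(\xi)$, with $\xi\le k$, is an integral over the simplex $s_1+\dots+s_n=\xi$, $s_i>0$. At most one variable $s_i$ exceeds $k/2$, and $t(s_j)\le\delta(s_i)$ for all $j\ne i$. The integrand is therefore at most $C^n$, while the simplex has volume $\xi^{n-1}/(n-1)!$. After rescaling the simplex, dominated convergence gives $\NN(W)(k)\to\NN(w)(k_0)$.

The same argument shows that $\NN(w)$ is continuous on $[0,k_0]$. Since $mw=\NN(w)$, the limit $\Theta$ exists and equals $2\pi\NN(w)(k_0)/|m'(k_0)|$. Now \eqref{Nk} follows from \eqref{onesided}.
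\end{proof}

\section{Proof of Theorem \ref{T2}}\label{S5}

It remains to show that $\Theta>0$. We use the square root of the complex velocity as the unknown. This is a natural quantity for capillary flows, as Crapper's solution \cite{Cr} shows.

\begin{proof}
Adjoin a unit $1$ to the convolution algebra of continuous functions on $[0,k_0)$. In this proof, powers and quotients of elements are taken in that algebra. Every convergent power series can be evaluated at continuous functions, and identities between such series are preserved. Multiplication by $\xi$ is a derivation, which corresponds to $D$. Multiplication by $e^{2\xi}$ is an automorphism.

The solution $w$ is real, by uniqueness. Put
$$\gamma(\xi)=\frac{e^{2\xi}-1}{2\xi}\ge1,\qquad p(\xi)=\frac{w(\xi)}{\gamma(\xi)}.$$
Since $M_1+iM_2=1/\gamma$ and $M_1-iM_2=e^{2\xi}/\gamma$, the quantities $z'$ and $\overline{z'}$ correspond to $1+p$ and $1+e^{2\xi}p$. Define real functions $f,g$ by
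$$U=(1+p)^{-1/2}=1-f,\qquad V=(1+e^{2\xi}p)^{-1/2}=1-g .$$
Then
\begin{equation}\label{fg}
g=e^{2\xi}f,\qquad p=2f+H,\qquad H=\sum_{n\ge2}(n+1)f^{*n}.
\end{equation}
The curvature in \eqref{bern} equals $\frac1{2i|z'|}\bigl(z''/z'-\overline{z''}/\overline{z'}\bigr)$. It corresponds to $U*(\xi V)-V*(\xi U)$, which is $U^2*\bigl(\xi(V/U)\bigr)$. So the equation in \eqref{borel} reads
$$\tfrac12U^2*V^2-\tfrac12+w-\beta\,U^2*\bigl(\xi(V/U)\bigr)=0 .$$
Divide by $U^2$, and use $U^{-2}=1+p$ and $V/U=1-(g-f)/(1-f)$. This gives
$$-g+\tfrac12g*g+(\gamma-\tfrac12)p+w*p+\beta\xi\,\frac{g-f}{1-f}=0 .$$
By \eqref{fg}, the part that is linear in $f$ is
$$\bigl[-e^{2\xi}+2\gamma-1+\beta\xi(e^{2\xi}-1)\bigr]f=-2\gamma mf .$$
We arrive at
\begin{equation}\label{positive}
2\gamma mf=\tfrac12\,g*g+(\gamma-\tfrac12)H+(\gamma p)*p+\beta\xi\sum_{n\ge1}(g-f)*f^{*n}.
\end{equation}

If $f>0$ on $(0,\xi)$, then by \eqref{fg} every term on the right is non-negative at $\xi$, and the first one is positive. Now $f\sim2\sigma\xi$ at the origin, and $m>0$ on $(0,k_0)$. Hence $f$ has no first zero, and $f>0$ on $(0,k_0)$. For $k_0/2<\xi<k_0$ it follows that
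$$mw=\gamma m(2f+H)\ge\tfrac12\,g*g\ge\tfrac12\int_{k_0/4}^{k_0/2}g(s)g(\xi-s)\,ds .$$
The last integral has a positive limit as $\xi\to k_0$. Therefore $\Theta>0$.
\end{proof}

\part{Ripples and non-existence of solitary waves}

We now compare the Fourier transform of an actual wave with $\Phi$. Since $\Phi$ solves the full equation up to an error $O(e^{-Lk})$, this step needs no exponential weights.

Throughout this part we consider a sequence of waves with $\beta\to\beta_0$ and $\rho:=\|\eta\|_{C^3}\to0$. Except at the end of Section \ref{S8}, we assume that $\alpha\le1$ and $\alpha\to1$, and we put $\eps=0$ if $\alpha=1$. We write $N$ or $N[\eta]$ for the right side of \eqref{eq}. An estimate holds ``with derivatives'' if it holds for each fixed derivative, far enough along the sequence.

\section{Local estimates for small waves}\label{S6}

Fix a small $\kappa>0$ such that the only zeros of $P$ in the strip $|\Im\xi|\le4\kappa$ are $\pm i\eps$ and $\pm k$. Put
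$$[f]_n(y)=\sum_{j\le n}\bigl\|e^{-\kappa|x-y|}f^{(j)}(x)\bigr\|_{L^2(dx)}.$$
Let $M$ be holomorphic and $O((1+|\xi|)^d)$ in that strip, with $d$ an integer. Then $[M(D)f]_n\le C[f]_{n+d}$ whenever $n,n+d\ge0$. Indeed, split $f$ smoothly into parts supported in $\pm(x-y)\ge-1$, and apply Plancherel's theorem with the weights $e^{\mp\kappa(x-y)}$. The same holds with $3\kappa$ in place of $\kappa$. Together with Sobolev's inequality, this gives the following rule.
\begin{itemize}
\item[(M)] If $\omega>0$ satisfies $\omega(x)\le e^{2\kappa|x-y|}\omega(y)$ for all $x,y$, and $f=O(\omega)$ with derivatives, then $M(D)f=O(\omega)$ with derivatives.
\end{itemize}

Next we separate the long wave from the ripples. This replaces the centre manifold reduction of \cite{IK2}. Write
$$\frac1{P(\xi)}=\frac A{\xi^2+\eps^2}+\frac B{k^2-\xi^2}+G(\xi),\qquad A=\frac1\sigma+O(\eps^2),\quad B=\frac{2k}{|P'(k)|}.$$
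The function $G$ is even, holomorphic and $O((1+|\xi|)^{-2})$ in the strip, if $\kappa$ is small enough. Let $q$ and $r$ be obtained from $\eta$ by applying the bounded holomorphic symbols $AP/(\xi^2+\eps^2)$ and $BP/(k^2-\xi^2)$. Then
\begin{equation}\label{qr}
\eta=q+r+h,\qquad q''=\eps^2q-AN,\qquad r''=-k^2r+BN,\qquad h=G(D)N .
\end{equation}
Put $Z=|q|+|q'|+|r|+|r'|$.

\begin{lemma}\label{local}
For each fixed $n$, we have $\|\eta\|_{C^n}\le C\rho$, $[\eta]_n\le C[\eta]_0$ and $[\eta]_n\le CZ$.
\end{lemma}

\begin{proof}
Write $\log z'=\tau+i\vartheta$. This function is $O(\rho)$ in $C^{1,1/2}$ of the closed strip. The harmonic function $\vartheta$ vanishes on the bed, and \eqref{bern} says that $\beta\vartheta_x=\alpha\eta e^\tau-\sinh\tau$ on the surface. So $\vartheta$ has one more derivative there than $\tau$. By Schauder's estimates and the Cauchy--Riemann equations, $\log z'$ gains one derivative. Induction proves the first assertion.

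It follows that $[N]_{n-2}\le C\rho[\eta]_n$ for $n\ge2$. The equation $\beta\eta''=\alpha\eta-u+N$ then gives $[\eta]_n\le C[\eta]_{n-1}$. Interpolating $[\eta]_1$ between $[\eta]_0$ and $[\eta]_2$ proves the second assertion.

Finally, solve the two differential equations in \eqref{qr} starting from the point $y$. Their homogeneous solutions grow at most like $Ce^{\kappa|x-y|/2}$. Variation of constants and Young's inequality give $[q]_n+[r]_n\le CZ+C[N]_{n-2}$. Also $[h]_n\le C[N]_{n-2}$. Hence $[\eta]_n\le CZ+C\rho[\eta]_n$, and the last term is absorbed.
\end{proof}

\section{Proof of Theorem \ref{T3}}\label{S7}

We may assume that $\theta\le1/4$. We may also assume that $a\le\eps^5$, since \eqref{lower} is obvious otherwise. By \eqref{H} and Lemma \ref{local},
\begin{equation}\label{env}
\eta=O(\eps^2e^{-\theta\eps|x|}+a)\qquad\text{with derivatives.}
\end{equation}

\subsection{Cutting off the tails}

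Let $\ell=\eps^{-3}$. Let $\chi$ be a cut-off function with uniformly bounded derivatives, equal to $1$ for $|x|\le\ell$ and to $0$ for $|x|\ge\ell+1$. Put $\tilde\eta=\chi\eta$. Since $e^{-\theta\eps\ell}=o(e^{-Lk})$, we have, with derivatives,
$$\tilde\eta=O\bigl(a_*e^{\kappa(\ell-|x|)}\bigr),\qquad \eta-\tilde\eta=O\bigl(a_*e^{\kappa(|x|-\ell)}\bigr).$$
Let $M$ be $P$ or one of the $M_j$, and let $\omega=a_*e^{-\kappa||x|-\ell|}$. By (M),
$$M(D)\tilde\eta-\chi M(D)\eta=(1-\chi)M(D)\tilde\eta-\chi M(D)(\eta-\tilde\eta)=O(\omega).$$
Since $N$ vanishes to second order, it follows that
\begin{equation}\label{cut}
N[\tilde\eta]=\chi N[\eta]+O(\eps^2\omega),\qquad F:=P(D)\tilde\eta-N[\tilde\eta]=O(\omega),
\end{equation}
with derivatives. In particular $|\hat F|\le Ca_*\langle\xi\rangle^{-2}$.

By \eqref{H}, $\|\tilde\eta-\eta_0\|_{L^1}=o(\eps)$. The intermediate value theorem gives $x_0=o(1/\eps)$ such that $\int\tilde\eta(x+x_0)\eta_0'(x)\,dx=0$. Let $\phi$ be the Fourier transform of $\tilde\eta(\cdot+x_0)$. It is entire, and $\int\xi\phi_0\phi\,d\xi=0$. By \eqref{env} and \eqref{cut}, on the real line,
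\begin{equation}\label{three}
|\phi-\phi_0|=o(\eps),\qquad |\phi|\le C\eps\langle\xi\rangle^{-4},\qquad |P\phi|\le C\eps^3\langle\xi\rangle^{-2}.
\end{equation}

Put $\|f\|_*=\eps^{-2}\|f\|_{L^1}+\eps^{-1}\|f\|_{L^\infty}$, so that $\|f*g\|_*\le\eps^2\|f\|_*\|g\|_*$. We claim that
\begin{equation}\label{close}
\|\langle\xi\rangle^2(\phi-\phi_0)\|_*\to0,\qquad \|\langle\xi\rangle^2(\Phi-\phi_0)\|_*\to0 .
\end{equation}
The second limit follows from \eqref{Phi}. In the first, the supremum is controlled by the first two bounds of \eqref{three}. For the integral, fix a large $\Lambda$. Use the first bound of \eqref{three} on $|\xi|\le\Lambda\eps$, the second on $||\xi|-k|\le\eps^2$, and the third, with \eqref{P}, elsewhere. The result is $o(\eps^2)+C\eps^2/\Lambda$, which proves the claim.

In particular the series $\NN(\phi)$ converges in $L^1\cap L^\infty$, and it is the transform of $N[\tilde\eta](\cdot+x_0)$.

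\subsection{Comparison with the truncated solution}

\begin{proposition}\label{compare}
We have $\NN(\phi)(k)=\NN(\Phi)(k)+o(a_*)$.
\end{proposition}

\begin{proof}
Put
$$\varphi=\phi-\Phi,\quad \Delta=\NN(\phi)-\NN(\Phi),\quad X=\|\langle\xi\rangle^2\varphi\|_{L^1},\quad Y=\eps X+a_* .$$
By \eqref{cut} and Proposition \ref{trunc},
\begin{equation}\label{Pphi}
P\varphi=\Delta+O(a_*\langle\xi\rangle^{-2}).
\end{equation}
By \eqref{N} and \eqref{close}, the coefficients $(b_1,\dots,b_4)$ in \eqref{diff} equal $(3\phi_0,0,0,2\beta\phi_0)$ up to $o(1)$ in $\|\cdot\|_*$. Hence $\|\Delta\|_*\le CX$, and
\begin{equation}\label{Y}
\|P\varphi\|_{L^\infty}+\|P\varphi\|_{L^1}\le CY .
\end{equation}

We first divide by $P$ near $k$; the point $-k$ is treated in the same way. In the complex disc $|\xi-k|\le\eps^3$, the function $P\phi$ is holomorphic and bounded by $1$, because $\tilde\eta(\cdot+x_0)$ is supported in $|x|\le2\eps^{-3}$. On the real diameter of this disc $\Phi=0$, so $|P\phi|\le CY$ there. Apply the two-constants theorem in each half disc. For $|\xi-k|\le\eps^4$ it gives
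$$|P\phi|\le(CY)^{1-C\eps}\le C'Y,$$
where we used $Y\ge e^{-\pi k/\eps}$. By the maximum principle, $|\phi|\le CY\eps^{-4}$ in this smaller disc. Elsewhere we use \eqref{P} and \eqref{Y}, with the supremum for $|\xi|\le k+1$ and the integral beyond. We obtain
\begin{equation}\label{high}
\int_{|\xi|\ge\sqrt\eps}\langle\xi\rangle^2|\varphi|\,d\xi\le CY\bigl(\eps^{-1/2}+|\log\eps|\bigr)\le C\eps^{-1/2}Y .
\end{equation}
Since $|3M_1+2\beta M_4-3|\le C\xi^2$, it follows that
\begin{equation}\label{Delta}
\|\Delta-3\phi_0*\varphi\|_{L^\infty}\le C\eps\bigl(\eps X+\eps^{-1/2}Y\bigr)+o(\eps X)=o(Y).
\end{equation}

For $|\xi|\le\sqrt\eps$ we have $P_0=(1+O(\eps))P$. There, \eqref{Pphi}, \eqref{Y} and \eqref{Delta} give
$$P_0\,(I-\TT_0)\varphi=O(a_*)+o(Y).$$
On $|\xi|\ge\sqrt\eps$, both $\varphi$ and $\TT_0\varphi$ have $L^1$ norm at most $C\eps^{-1/2}Y$. As $\int d\xi/P_0\le C/\eps$, we get
$$\eps\,\|(I-\TT_0)\varphi\|_{L^1}\le Ca_*+o(Y).$$
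Since $\Phi$ is even, $\int\xi\phi_0\varphi\,d\xi=0$. Proposition \ref{L1} and \eqref{high} now give $Y\le Ca_*+o(Y)$, and so $Y\le Ca_*$.

Finally, by \eqref{high},
$$|\phi_0*\varphi|(k)\le C\eps^{1/2}Y+X\sup_{s\ge k/2}\phi_0(s)=o(Y).$$
Together with \eqref{Delta}, this proves that $\Delta(k)=o(a_*)$.
\end{proof}

\subsection{End of the proof of Theorem \ref{T3}}

\begin{proof}
Put $c(x)=(r'+ikr)e^{-ikx}/(ik)$ and $c_\pm=c(\pm\ell)$. Then $r=\Re(c\,e^{ikx})$, and \eqref{qr} gives
$$c'=\frac{2}{i|P'(k)|}\,Ne^{-ikx}.$$
For $\ell\le\pm x\le2\ell$, it follows from \eqref{env} that $c(x)-c_\pm=O(\ell a_*^2)$. In the same range $h=O(a_*^2)$, by (M). Since $q$ is bounded, $q=\frac A{2\eps}e^{-\eps|\cdot|}*N$, and this is $O(\eps^{-2}a_*^2)$ there. All three errors are $o(a_*)$. Hence $\eta=\Re(c_\pm e^{ikx})+o(a_*)$ in that range.

Integrating $c'$ over $[-\ell,\ell]$ and using \eqref{cut}, we find
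$$|c_+-c_-|=\frac{4\pi}{|P'(k)|}\,|\NN(\phi)(k)|+o(a_*).$$
Proposition \ref{compare} and \eqref{Nk} turn this into \eqref{jump}. By \eqref{H}, $|c_\pm|\le a+o(a_*)$. So \eqref{jump} implies \eqref{lower}.
\end{proof}

\section{Proof of Theorem \ref{T1}}\label{S8}

We show that every small solitary wave has a single crest and satisfies \eqref{H} with $a=0$. The tool is the conservation of flow force \cite{BL}, in which the long wave and the ripples appear with opposite signs.

\subsection{The flow force}

Put $Z_1=\eps|q|+q^2+|q'|+|r|+|r'|$. Note that $Z^2\le CZ_1$ and $Z_1\le CZ\le C\rho$.

\begin{proposition}\label{force}
For a solitary wave, at every point,
\begin{gather}
q''=\eps^2q-\tfrac32Aq^2+O(ZZ_1),\label{qq}\\
q'^2=\eps^2q^2-Aq^3+\frac AB\,(r'^2+k^2r^2)+O(Z^2Z_1).\label{energy}
\end{gather}
\end{proposition}

\begin{proof}
Fix $y$. By Lemma \ref{local}, $[\eta]_n(x)\le Ce^{\kappa|x-y|}Z(y)$. So $N$, and by (M) also $h$, is $O(Z(y)^2e^{2\kappa|x-y|})$ with derivatives. Variation of constants in \eqref{qr} then gives
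$$\eta(x)-q(y)=O\bigl(Z_1(y)e^{2\kappa|x-y|}\bigr)\qquad\text{with derivatives.}$$
The symbol in \eqref{zeta} equals $1$ at the origin. Hence, by (M), at $x=y$ we have $\zeta=q+O(Z_1)$ uniformly in $\nu\in[-1,0]$, and $v,u',v'=O(Z_1)$. Thus $N=\frac32q^2+O(ZZ_1)$, which is \eqref{qq}.

Define
$$S(x)=\frac12\int_{-1}^0\Re\frac{\zeta^3}{1+\zeta}\,d\nu+\beta\Bigl(\frac{1+u}{|z'|}-1+\frac{v^2}2\Bigr),$$
where the last term is taken on the surface. The function $\zeta$ is holomorphic and is real on the bed. So the derivative of the integral is the value of $\Im\bigl(\zeta^3/(1+\zeta)\bigr)$ on the surface, namely $v(2u-1+|z'|^{-2})$. The derivative of $(1+u)/|z'|$ is $-v$ times the curvature. Comparing with \eqref{bern} and \eqref{eq}, we see that $S'=N\eta'$. The estimates above give $S=\frac12q^3+O(Z^2Z_1)$.

The operator $G(D)$ is convolution with an even function $\Gamma$, and $e^{3\kappa|x|}\Gamma'$ is bounded in $L^2$. Put
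$$S_1(x)=\iint_{s<x<s'}N(s)\,\Gamma'(s-s')\,N(s')\,ds\,ds'.$$
Then $S_1=O(Z^4)$. Since $\Gamma'$ is odd, $S_1'=Nh'$. By \eqref{qr}, the quantity
\begin{equation}\label{const}
\frac{q'^2-\eps^2q^2}{2A}-\frac{r'^2+k^2r^2}{2B}+S-S_1
\end{equation}
has derivative $N(-q'-r'+\eta'-h')=0$. It tends to zero at infinity, because $Z\le C[\eta]_2\le C[\eta]_0$. It therefore vanishes identically, which gives \eqref{energy}.
\end{proof}

\subsection{End of the proof of Theorem \ref{T1}}

\begin{proof}
If the theorem is false, there is a sequence of solitary waves with $\rho\to0$, along which $\beta$ and $\alpha$ converge. Suppose first that $\alpha\to1$.

Write $\mathcal R=\frac AB(r'^2+k^2r^2)$. We have $Z^2Z_1\le2q^2Z_1+2Z_1^3$ and $q^2Z_1\le C\sqrt\rho\,(Z_1^2+|q|^3)$. So \eqref{energy} becomes
\begin{equation}\label{en2}
q'^2=\eps^2q^2-Aq^3+\mathcal R+o(1)\bigl(q'^2+\eps^2q^2+|q|^3+\mathcal R\bigr),
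\end{equation}
uniformly in $x$. By Lemma \ref{local}, $Z$ vanishes nowhere.

Consider a critical point of $q$. If $q\le0$ there, then \eqref{en2} forces $q=\mathcal R=0$, so $Z=0$, which is impossible. Hence $q>0$, and \eqref{en2} gives $\eps^2\le(A+o(1))q$ and $\mathcal R\le Cq^3$. Thus $Z\le Cq$ and $Z_1=o(q)$ at this point, and \eqref{qq} shows that $q''<0$.

Every critical point of $q$ is therefore a strict maximum with a positive value. As $q$ vanishes at infinity, it has exactly one critical point, which we move to $x=0$. So $q$ is positive, and strictly monotone on each half line.

By \eqref{en2}, $\mathcal R\le C(q'^2+q^3)$ everywhere, and so $|q''|\le C(\eps^2q+q^2+q'^2)$. Take $q$ as the variable on each half line. Since $d(q'^2)/dq=2q''$, Gronwall's lemma gives $q'^2\le C(\eps^2q^2+q^3)$. Hence $Z\le Cq$ and $Z_1=o(q)$ uniformly on $\RR$. Using \eqref{qq} and integrating once more, we get
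$$\eta=(1+o(1))q,\quad q''=\eps^2q-\bigl(\tfrac32A+o(1)\bigr)q^2,\quad q'^2=\eps^2q^2-(A+o(1))q^3 .$$
The last relation excludes $\eps=0$, and gives $q(0)=(\sigma+o(1))\eps^2$. By the second relation, $Q(s)=q(s/\eps)/(\sigma\eps^2)$ converges locally uniformly to $\sech^2(s/2)$. By the third, $|Q'|\ge Q/2$ wherever $Q\le1/2$, so $Q(s)\le Ce^{-|s|/2}$.

Thus \eqref{H} holds with $\theta=1/4$ and $a=0$. Theorem \ref{T3} gives $\Theta(\beta_0)\le0$, which contradicts Theorem \ref{T2}.

Suppose finally that $\alpha$ tends to a limit less than $1$. For small $\kappa$, the only zeros of $P$ in the strip are then $\pm k$. Section \ref{S6} and the conservation law \eqref{const} remain valid with all terms involving $q$ deleted, and $S-S_1=O(Z^3)$. Hence $r'^2+k^2r^2=O(Z^3)$, where now $Z=|r|+|r'|\le C\rho$. This forces $Z=0$, and then $\eta=0$ by Lemma \ref{local}, a contradiction.
\end{proof}

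\begin{thebibliography}{99}

\bibitem{AY} T. R. Akylas and T.-S. Yang, \emph{On short-scale oscillatory tails of long-wave disturbances}, Stud. Appl. Math. 94 (1995), 1--20.

\bibitem{AK} C. J. Amick and K. Kirchg\"assner, \emph{A theory of solitary water-waves in the presence of surface tension}, Arch. Rational Mech. Anal. 105 (1989), 1--49.

\bibitem{AM} C. J. Amick and J. B. McLeod, \emph{A singular perturbation problem in water waves}, Stability Appl. Anal. Contin. Media 1 (1991), 127--148.

\bibitem{BGLP} R. Barrio, V. Gelfreich, J. T. L\'azaro and J. R. Pacha, \emph{Singularly embedded solitons and Stokes phenomenon in the fifth order KdV equation}, arXiv:2611.18102.

\bibitem{Be} J. T. Beale, \emph{Exact solitary water waves with capillary ripples at infinity}, Comm. Pure Appl. Math. 44 (1991), 211--257.

\bibitem{BL} T. B. Benjamin and M. J. Lighthill, \emph{On cnoidal waves and bores}, Proc. Roy. Soc. London A 224 (1954), 448--460.

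\bibitem{CVL} A. R. Champneys, J.-M. Vanden-Broeck and G. J. Lord, \emph{Do true elevation gravity-capillary solitary waves exist? A numerical investigation}, J. Fluid Mech. 454 (2002), 403--417.

\bibitem{CT} O. Costin and S. Tanveer, \emph{Nonlinear evolution PDEs in $\RR^+\times\CC^d$: existence and uniqueness of solutions, asymptotic and Borel summability properties}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 24 (2007), 795--823.

\bibitem{Cr} G. D. Crapper, \emph{An exact solution for progressive capillary waves of arbitrary amplitude}, J. Fluid Mech. 2 (1957), 532--540.

\bibitem{FH} K. O. Friedrichs and D. H. Hyers, \emph{The existence of solitary waves}, Comm. Pure Appl. Math. 7 (1954), 517--550.

\bibitem{GS} V. Gelfreich and D. Sauzin, \emph{Borel summation and splitting of separatrices for the H\'enon map}, Ann. Inst. Fourier 51 (2001), 513--567.

\bibitem{GJ} R. Grimshaw and N. Joshi, \emph{Weakly nonlocal solitary waves in a singularly perturbed Korteweg--de Vries equation}, SIAM J. Appl. Math. 55 (1995), 124--135.

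\bibitem{IK1} G. Iooss and K. Kirchg\"assner, \emph{Bifurcation d'ondes solitaires en pr\'esence d'une faible tension superficielle}, C. R. Acad. Sci. Paris S\'er. I 311 (1990), 265--268.

\bibitem{IK2} G. Iooss and K. Kirchg\"assner, \emph{Water waves for small surface tension: an approach via normal form}, Proc. Roy. Soc. Edinburgh A 122 (1992), 267--299.

\bibitem{KdV} D. J. Korteweg and G. de Vries, \emph{On the change of form of long waves advancing in a rectangular canal, and on a new type of long stationary waves}, Phil. Mag. 39 (1895), 422--443.

\bibitem{Lo1} E. Lombardi, \emph{Orbits homoclinic to exponentially small periodic orbits for a class of reversible systems. Application to water waves}, Arch. Rational Mech. Anal. 137 (1997), 227--304.

\bibitem{Lo2} E. Lombardi, \emph{Oscillatory integrals and phenomena beyond all algebraic orders}, Lecture Notes in Math. 1741, Springer, 2000.

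\bibitem{LCZ} Z. Luo, H. Chen and C. Zhang, \emph{Exponential type Nagumo norms and summability of formal solutions of singular partial differential equations}, Ann. Inst. Fourier 62 (2012), 571--618; arXiv:1102.1158.

\bibitem{PRG} Y. Pomeau, A. Ramani and B. Grammaticos, \emph{Structural stability of the Korteweg--de Vries solitons under a singular perturbation}, Physica D 31 (1988), 127--134.

\bibitem{Su1} S. M. Sun, \emph{Existence of a generalized solitary wave solution for water with positive Bond number less than $1/3$}, J. Math. Anal. Appl. 156 (1991), 471--504.

\bibitem{Su2} S. M. Sun, \emph{Non-existence of truly solitary waves in water with small surface tension}, Proc. Roy. Soc. London A 455 (1999), 2191--2228.

\bibitem{SS} S. M. Sun and M. C. Shen, \emph{Exponentially small estimate for the amplitude of capillary ripples of a generalized solitary wave}, J. Math. Anal. Appl. 172 (1993), 533--566.

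\bibitem{YA} T.-S. Yang and T. R. Akylas, \emph{Weakly nonlocal gravity-capillary solitary waves}, Phys. Fluids 8 (1996), 1506--1514.

\end{thebibliography}

\end{document}
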